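# A Harnack inequality for the thin-film equation and the regularity of its free boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Harnack inequality for the thin-film equation with weak slippage: the mean height of the film on a ball is controlled by a mean of negative order at an intrinsic later time. It holds for all compactly supported energy-dissipating weak solutions, with $2<n<3$ in one dimension, $2.1\le n<3$ in two dimensions and $2.25\le n<3$ in three. We deduce counterparts of two basic theorems on the porous medium equation. The first is the Aronson–Caffarelli estimate, with its sharp exponents. The second is the Caffarelli–Friedman theorem: away from the initial support, the free boundary never stops and is a Hölder graph in space-time. We also show that this part of the free boundary has measure zero at every time. The proof rests on a monotonicity formula with a bounded weight, whose only loss term is the height of the film at one point.

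## 1. Introduction

### 1.1. The thin-film equation

We study nonnegative solutions of
$$\partial_t u=-\nabla\cdot(u^n\nabla\Delta u)\qquad\text{in }\mathbb R^d\times(0,\infty)\tag{1.1}$$
with zero contact angle. Here $u$ is the height of a viscous film moved by surface tension. The exponents $2<n<3$ model weak slippage, between Navier slip and no slip.

For the porous medium equation, much of the qualitative theory rests on Harnack inequalities. Aronson and Caffarelli [1] bounded the mass in a ball by a later value at its centre, and DiBenedetto [10] proved an intrinsic local inequality. Caffarelli and Friedman [5] showed that a free boundary which has started to move never stops and is Hölder continuous. These results use the second-order structure of the equation. Equation (1.1) has no comparison principle, and to our knowledge no Harnack inequality is known for it.

For $2<n<3$, weak solutions exist and propagate with finite speed [3, 14, 15], and their supports do not shrink [2, 4]. Sufficient conditions for a waiting time go back to [8]. The first bounds forcing the free boundary to move are due to Fischer [11, 12, 13], who found that entropies with singular weights increase as long as the film avoids the singularity. De Nitti and Fischer [9] gave a sufficient condition for a waiting time in terms of the local mass, and proved that it is necessary for $d=1$.

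More recently, Cornalba, Fischer and Maringová Kokavcová [6] proved Hölder continuity of solutions for $d=2$. Hilder and Jansen [16] proved that positive periodic solutions in one dimension stay positive for $n\ge 87/38$. Taranets and Chugunova [19] obtained uniqueness under structural assumptions at the contact points.

### 1.2. Informal summary of the results

Throughout the paper we assume
$$d=1,\ \ 2<n<3,\qquad\text{or}\qquad d=2,\ \ \tfrac{21}{10}\le n<3,\qquad\text{or}\qquad d=3,\ \ \tfrac94\le n<3.\tag{1.2}$$
Write $(f)_B$ for the mean of $f$ over $B$. If $h=(u(t_0))_{B_r}>0$ and $0<p<n-\frac32$, our main result gives
$$(u(t_0))_{B_r}\le C\,\big(u^{-p}(t_0+T)\big)_{B_r}^{-1/p},\qquad T=C_0^n\,r^4h^{-n}.\tag{1.3}$$
The constants do not depend on the solution, and the film may be dry on most of the ball at time $t_0$. This compares with earlier work as follows.

- The results of [9, 11, 12, 13] bound the time at which the support reaches a point. Inequality (1.3) bounds the film from below after its arrival, and it applies equally inside the support.
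- The positivity results of [2, 4, 16] propagate positivity that is already present. Inequality (1.3) creates positivity from mass alone, in a scale-invariant way.
- For $d\ge2$, the upper bounds on waiting times in [12] and [9, Remark 2.4] require a smooth initial boundary. We need no geometric assumption, so our estimate can be restarted at every time. This yields regularity of the free boundary for arbitrary data.

We do not reach Navier slip, $n=2$, nor the short intervals above $2$ omitted in (1.2); see Remark 4.3. We also do not bound the infimum of $u$. Some condition at infinity is necessary, since the stationary solution $(x_1)_+^2$ violates (1.3). The restriction $n<3$ reflects the pinning of contact lines without slip [2, 18].

**Notation.** We write $u(t)=u(\cdot,t)$, $B_r=B_r(0)$ and $0^{-p}=\infty$. Constants depend only on $d$ and $n$, and on $p$ where it occurs. The relation $F\equiv G$ means that $F-G$ is a divergence. For symmetric matrices we set
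$$Q(X)=\tfrac23|X|^2+\tfrac13(\operatorname{tr}X)^2,$$
and $Q(X,X')$ is the associated bilinear form.

## 2. Main results

**Definition 2.1.** For $x\notin\operatorname{supp}u_0$, the *waiting time* is $T^*(x)=\inf\{t>0:x\in\operatorname{supp}u(t)\}$.

The notion of solution is recalled in Definition 2.5.

**Theorem 2.2 (Harnack inequality).** *Assume (1.2). There are constants $C_0,c_0>0$, and $c_p>0$ for each $p\in(0,n-\frac32)$, with the following property. Let $u$ be a solution, $x_0\in\mathbb R^d$, $t_0\ge0$, $T>0$ and $r>0$. Suppose that for some $\rho\ge r$*
$$(u(t_0))_{B_\rho(x_0)}\ge C_0\,(\rho^4/T)^{1/n}.\tag{2.1}$$
*Then*
$$\big(u^{-p}(t_0+T)\big)_{B_r(x_0)}^{-1/p}\ge c_p\,(r^4/T)^{1/n},\tag{2.2}$$
*and*
$$\int_{t_0}^{t_0+T}u^n(x,t)\,dt\ge c_0r^4\qquad\text{for every }x\in B_r(x_0).\tag{2.3}$$

Taking $\rho=r$ and equality in (2.1) gives (1.3).

**Corollary 2.3 (Aronson–Caffarelli estimate).** *Assume (1.2). For every solution and all $x_0$, $t_0\ge0$ and $r,T>0$,*
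$$\int_{B_r(x_0)}u(t_0)\,dx\le C\Big(r^{d+\frac4n}\,T^{-\frac1n}+T^{\frac d4}H^{1+\frac{nd}4}\Big),\qquad H^n=\frac1T\int_{t_0}^{t_0+T}u^n(x_0,t)\,dt.$$

The last term has the scaling of the source-type solution, whose height at time $T$ is of order $M^{4/(4+nd)}T^{-d/(4+nd)}$ for mass $M$.

**Theorem 2.4 (Regularity of the free boundary).** *Assume (1.2), let $u$ be a solution, and put $\Omega=\mathbb R^d\setminus\operatorname{supp}u_0$. Then $0<T^*<\infty$ in $\Omega$, and the following hold.*

*a) There is $\alpha=\alpha(d,n)>0$ such that, for $x\in\Omega$ and $D=\operatorname{dist}(x,\operatorname{supp}u_0)$,*
$$|T^*(x)-T^*(y)|\le C\,T^*(x)\,\big(|x-y|/D\big)^{\alpha}\qquad\text{whenever }|x-y|\le D/4.$$

*b) For every $t>0$ we have $\Omega\cap\operatorname{supp}u(t)=\{T^*\le t\}$. Moreover, $u^{-p}(t)$ is locally integrable in $\{T^*<t\}$ for all $p\in(0,n-\frac32)$.*

*c) For every $t>0$, the set $\{T^*=t\}$ has Lebesgue measure zero.*

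Thus the space-time free boundary over $\Omega$ is the graph of $T^*$. In particular, no point of $\Omega$ lies on the free boundary at two different times.

**Definition 2.5.** Let $u_0\in H^1(\mathbb R^d)$ be nonnegative, compactly supported and not identically zero. A *solution* is an energy-dissipating weak solution in the sense of [9, Definition 2.5] whose support is bounded on bounded time intervals. That is, $u\ge0$, and on every bounded time interval:

a) $u\in L^\infty_t(H^1\cap L^1)$ and $\nabla u^{(n+2)/6}\in L^6$, while $u^{(n-2)/2}\nabla u\otimes D^2u$ and $\chi_{\{u>0\}}u^{n/2}\nabla\Delta u$ belong to $L^2$.

b) $D^2u^{(n+q)/2}\in L^2$ and $\nabla u^{(n+q)/4}\in L^4$ for every $q\in(0,3-n)$.

c) $\partial_tu\in L^2_t((W^{1,s})')$ for $s>\frac{4d}{2d+n(2-d)}$, and $\partial_tu+\nabla\cdot J=0$ weakly, where $J=\chi_{\{u>0\}}u^n\nabla\Delta u$.

d) $u(t)\to u_0$ in $L^1$ as $t\to0$.

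Such solutions exist [3, 15]. They conserve mass, belong to $C([0,\infty);L^1)$, and satisfy $u(t)\in H^1$ for every $t$. For almost every $t$, the function $u(t)$ is continuous and lies in $H^3_{\rm loc}(\{u(t)>0\})$. Pointwise values refer to these times. The class is invariant under translations, forward shifts in time, and the scalings
$$u\mapsto h^{-1}u(\rho x,\rho^4h^{-n}t).\tag{2.4}$$

## 3. Strategies for the proofs of the main results

### 3.1. Strategy for the monotonicity formula

Following Fischer, we differentiate $\int u^q\phi\,dx$ with $0<q<1$. To obtain a scale-invariant lower bound, the weight must decay faster than $|x|^{-d-4q/n}$. We take $q$ small, so that the essential case is the formal limit $\int|x|^{-d}\log u\,dx$.

In logarithmic polar coordinates, the production of this quantity has constant coefficients. We write it as a sum of squares by integrating by parts, in the spirit of [7, 17]. We do this for all weights $|x|^\gamma$ with $-d-\delta\le\gamma\le0$.

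Letting the exponent vary slowly from $0$ to $-d-\delta$ then gives a *bounded* weight. Hardy's inequality reduces all errors to the value of $u$ at the centre. The resulting formula remains valid when the film covers the centre.

### 3.2. Strategy for the Harnack inequality and the free boundary

Distant mass may flood the ball at any time, and we have no a priori bound on it. We therefore select the last time at which (2.1) holds on some scale, a variant of the usual point-picking argument. From then on, the local mass is bounded on all scales at least $r$.

The monotonicity formula forces the film to be thick near each point at some time. An entropy of negative order carries this information to the final time.

Combining Theorem 2.2 with the lower bound on waiting times in [9] determines the remaining waiting time, up to a constant factor, at every instant. An iteration of the kind used in [5] then gives Theorem 2.4.

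## 4. Proof of the monotonicity formula

**Proposition 4.1.** *Assume (1.2). There are $\delta>0$, $q\in(0,3-n)$ with $4q<n\delta$, and a smooth weight $\phi$ comparable to $(1+|x|)^{-d-\delta}$, with the following property. Put $m=n+q$. For every solution, $A(t)=\int u^q(t)\phi\,dx$ is locally absolutely continuous, and for almost every $t$*
$$A'(t)\ge c\int\phi\Big(|\nabla u^{m/4}|^4+\frac{u^m}{(1+|x|)^4}\Big)dx-Cu^m(0,t).\tag{4.1}$$

*Proof. Step 1. The production term.* Let $\mathcal V$ be the class of compactly supported $V\ge0$ with $V\in H^2$ and $\sqrt V\in W^{1,4}$. Set
$$Y_V=\frac{|\nabla V|^2}{V}=4|\nabla\sqrt V|^2,\qquad \mathcal D=|D^2V|^2+Y_V^2,\qquad\mathcal E=\mathcal D+\frac{V^2}{|x|^4}.$$
For almost every $t$ we have $V=u^{m/2}(t)\in\mathcal V$. Lemma A.1 with $G(z)=z^q$ gives $A'=4qm^{-2}I_q[\phi]$, where $\theta_m=1-2/m$ and
$$I_q[\phi]=\int(\Delta V-\theta_mY_V)\Big[(1-q)\phi(\Delta V+\theta_mY_V)-(m+q-2)\nabla\phi\cdot\nabla V-\tfrac m2V\Delta\phi\Big]dx.$$
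We regard $I_q[\phi]$ as a functional on $\mathcal V$. We first study $I_0$, for which $m=n$ and $\theta:=\theta_n\in(0,\frac13)$.

In integrations by parts against compactly supported weights, we may assume that $V$ is smooth and positive. Indeed, we can replace $V$ by $V+\varepsilon$ and mollify, using $H^2\subset W^{1,4}\cap C^0$. Then $Y_{V+\varepsilon}\to Y_V$ in $L^2$ as $\varepsilon\to0$.

*Step 2. Weights that are constant near the origin.* We have $Q(D^2V)\equiv(\Delta V)^2$ and
$$2Q\big(D^2V,\nabla V\otimes\nabla V/V\big)=\frac{2}{3V}\nabla\cdot(|\nabla V|^2\nabla V)\equiv\tfrac23Y_V^2.\tag{4.2}$$
Hence
$$(\Delta V)^2-\theta^2Y_V^2\equiv Q\Big(D^2V-\frac{\nabla V\otimes\nabla V}{3V}\Big)+\Big(\frac19-\theta^2\Big)Y_V^2\ge c\,\mathcal D.$$
The vector field hidden in $\equiv$ is bounded by $C|\nabla V|(|D^2V|+Y_V)$.

Let $\psi=\chi(\log|x|)\ge0$, with $\chi=1$ near $-\infty$ and $\chi=0$ near $+\infty$. Since $|\nabla V|^2=VY_V$, we obtain
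$$I_0[\psi]\ge\int\big(c\psi\,\mathcal D-C(|\chi'|+|\chi''|)\,\mathcal E\big)dx.\tag{4.3}$$

*Step 3. A slowly varying exponent.* Take $\delta$ from Lemma 4.2 below. Choose a smooth $\Gamma:\mathbb R\to[-d-\delta,0]$ with $\Gamma=0$ on $(-\infty,0]$ and $\Gamma=-d-\delta$ on $[1,\infty)$. For a large number $\ell$, put $s=\log|x|$ and
$$\phi=\exp\int_0^s\Gamma(s'/\ell^2)\,ds'.$$

Choose $0\le\zeta\in C_c^\infty(-1,1)$ with $\sum_{j\in\mathbb Z}\zeta(\cdot-j)=1$. Set $\zeta_j=\zeta(s/\ell-j)$ and $\psi=\sum_{j<0}\zeta_j$. Then $\psi$ vanishes outside $B_1$, and $\phi=1$ in $B_1$.

For $j\ge0$, write $\phi\zeta_j=|x|^{\gamma_j}\chi_j(s)$ with $\gamma_j=\Gamma(j/\ell)$. On $\operatorname{supp}\zeta_j$, the first two $s$-derivatives of $\log(\phi|x|^{-\gamma_j})$ are $O(1/\ell)$. Therefore $|x|^{\gamma_j}(|\chi_j'|+|\chi_j''|)\le C\phi/\ell$ there.

Apply (4.3) to $\psi$ and Lemma 4.2 to each $\phi\zeta_j$. Summing gives
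$$I_0[\phi]\ge c\int\phi\,\mathcal D\,dx+c\int_{|x|>1}\phi\frac{V^2}{|x|^4}dx-\frac C\ell\int_{|x|>e^{-\ell}}\phi\,\mathcal E\,dx,\tag{4.4}$$
with $c$ and $C$ independent of $\ell$.

*Step 4. Conclusion.* Since $d<4$, Hardy's inequality gives
$$\int_{B_1}\frac{|\sqrt V-\sqrt{V(0)}|^4}{|x|^4}dx\le C\int_{B_1}Y_V^2\,dx.$$
Consequently
$$\int_{e^{-\ell}<|x|<1}\frac{V^2}{|x|^4}dx+\int_{B_1}V^2dx\le C\int_{B_1}\mathcal D\,dx+C_\ell V(0)^2,$$
where $C$ is again independent of $\ell$. Fix $\ell$ so large that the last term of (4.4) is absorbed, up to a multiple of $V(0)^2$. Then
$$I_0[\phi]\ge cF-CV(0)^2,\qquad F=\int\phi\Big(\mathcal D+\frac{V^2}{(1+|x|)^4}\Big)dx.$$
Since $|D^j\phi|\le C\phi(1+|x|)^{-j}$ for $j=1,2$, we also have $|I_q[\phi]-I_0[\phi]|\le CqF$. Choosing $q$ small proves (4.1). $\square$

The argument relied on the following inequality. This is where the lower bounds on $n$ in (1.2) enter.

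**Lemma 4.2.** *Assume (1.2). There is $\delta>0$ such that for all $\gamma\in[-d-\delta,0]$, $V\in\mathcal V$ and $0\le\chi\in C_c^\infty(\mathbb R)$, with $\chi$ evaluated at $\log|x|$,*
$$I_0[|x|^\gamma\chi]\ge\int|x|^\gamma\big(c\chi-C|\chi'|-C|\chi''|\big)\,\mathcal E\,dx.$$

*Proof. Step 1. Passage to the cylinder.* Put
$$\beta=\frac{4-d-\gamma}{n},\qquad\sigma=\beta-\gamma=(n+1)\beta+d-4,\qquad V=|x|^{n\beta/2}v(s,\omega),$$
where $x=e^s\omega$. In this proof, derivatives of $v$ refer to the product metric on $\mathbb R\times S^{d-1}$. Let $L$ be its Laplacian and $\nabla'$ the spherical gradient, with $\nabla'=0$ if $d=1$.

The measure $|x|^\gamma\mathcal E\,dx$ is comparable to $e\,ds\,d\omega$, where $e=|D^2v|^2+Y_v^2+v^2$. Up to terms bounded by $C\int(|\chi'|+|\chi''|)e$, substitution gives $I_0[|x|^\gamma\chi]=\int\chi\,\mathcal I\,ds\,d\omega$, with
$$\mathcal I=\big(Lv-\theta Y_v+av_s+\tfrac n2bv\big)\big(Lv+\theta Y_v+a'v_s+\tfrac n2b'v\big),$$
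$$a=2\beta+d-2,\qquad a'=(n-1)\sigma+2-\beta,\qquad b=\beta(\beta+d-2),\qquad b'=(2-\beta)\sigma.$$
Note that $a'-a=(n-2)(\sigma+\beta)$.

We use $v_sLv\equiv0$, $vv_s\equiv0$ and $vLv\equiv-|\nabla v|^2$. With $K=b+(n-1)b'$, this yields
$$\mathcal I\equiv(Lv)^2-\theta^2Y_v^2-\theta(a'-a)Y_vv_s+aa'v_s^2-K|\nabla v|^2+\tfrac{n^2}4bb'v^2.\tag{4.5}$$

*Step 2. Completing the square.* Let $P$ be the projection onto the spherical directions. For constants $\lambda,\tau,\mu$, set
$$X=D^2v-\lambda\frac{\nabla v\otimes\nabla v}{v}+\tau v_s\,\mathrm{Id}+\mu vP.$$
Bochner's formula gives $Q(D^2v)\equiv(Lv)^2-\frac23(d-2)|\nabla'v|^2$, and (4.2) holds on the cylinder. Expanding the square, we find
$$\begin{aligned}Q(X)\equiv{}&(Lv)^2-\lambda(\tfrac23-\lambda)Y_v^2-\tfrac{2(d+2)}3\lambda\tau Y_vv_s+\tfrac{d(d+2)}3\tau^2v_s^2+\tfrac{d^2-1}3\mu^2v^2\\&-\tfrac23(d-2)|\nabla'v|^2-\tfrac23\mu(1+\lambda)\big((d+1)|\nabla'v|^2+(d-1)v_s^2\big).\end{aligned}$$
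Put $K'=K-\frac23(d-2)$ and choose
$$\tau=\frac{3\theta(a'-a)}{2(d+2)\lambda},\qquad\mu=\frac{3K'}{2(d+1)(1+\lambda)}.$$
Comparison with (4.5) gives
$$\mathcal I\equiv Q(X)+c_1Y_v^2+c_2v_s^2+c_3v^2,\tag{4.6}$$
where
$$\begin{aligned}c_1&=\lambda(\tfrac23-\lambda)-\theta^2,\\ c_2&=aa'-K+\tfrac{d-1}{d+1}K'-\tfrac{3d}{4(d+2)}\tfrac{\theta^2}{\lambda^2}(a'-a)^2,\\ 4c_3&=n^2bb'-\tfrac{3(d-1)}{d+1}\tfrac{K'^2}{(1+\lambda)^2}.\end{aligned}$$

The vector fields hidden in (4.6) are bounded by $Ce$. If all $c_i$ are positive, the right-hand side of (4.6) is at least $ce$, and the lemma follows. By continuity, it suffices to check positivity for $\gamma\in[-d,0]$, that is, for $\beta\in[\frac{4-d}n,\frac4n]$.

We will always take
$$\tfrac13\le\lambda<\lambda_+(\theta):=\tfrac13+\sqrt{\tfrac19-\theta^2}.$$
Then $c_1>0$ and $\theta/\lambda\le1$. Since $b,b'>0$, we may put $\xi=\sqrt{b'/b}$.

*Step 3. The case $d=1$.* Take $\lambda=\frac13$. Clearly $c_3>0$. With $k=n-2\in(0,1)$ and $z=\beta-1>0$, we compute
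$$aa'-K=1+3k(k+1)z+3(n^2-2)z^2,\qquad 0<a'-a\le k(2+5z).$$
The first expression exceeds $\frac14k^2(2+5z)^2$ coefficient by coefficient. Hence $c_2>0$.

*Step 4. The case $d=2$.* Put $k=\sigma/\beta\in[1,1+\frac n2]$. Then
$$a=2\beta,\qquad a'=((n-2)k+n)\beta,\qquad b=\beta^2,\qquad\xi^2=k(n-k)\in\Big[\frac{n^2-4}4,\frac{n^2}4\Big].$$
Since $\frac38(k+1)^2\le2k$ on $[1,\frac52]$, we obtain
$$\frac{c_2}{\beta^2}\ge2(n-2)k-\frac38(n-2)^2(k+1)^2+2n-\frac23-\frac{(n-1)n^2}6\ge n-\frac23.$$

The condition $c_3>0$ reads
$$\frac1{n\xi}+\frac{(n-1)\xi}{n}<1+\lambda.$$
The left-hand side is convex in $\xi$. At $\xi=n/2$ it is at most $11/9<4/3$. At $\xi=\frac12\sqrt{n^2-4}$ it equals
$$R(\theta)=\frac1{2\sqrt{\theta(2-\theta)}}+\theta^{3/2}\,\frac{\sqrt{2-\theta}}{1-\theta}.$$
The first summand is convex, and the second is a product of nonnegative increasing convex functions. Thus $R$ is convex, while $\lambda_+$ is concave.

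Our range of $n$ corresponds to $\frac1{21}\le\theta<\frac13$. At the endpoints,
$$R(\tfrac1{21})<1.656<1.663<1+\lambda_+(\tfrac1{21}),\qquad R(\tfrac13)<1.05<1+\lambda_+(\tfrac13).$$
Hence $R<1+\lambda_+$ throughout, and we take $\lambda$ close to $\lambda_+$.

*Step 5. The case $d=3$.* Take $\lambda=\frac13$. Here $a=2\beta+1$ and $0\le a'-a\le5\beta-1$, so $\frac9{20}(a'-a)\le a$. Using $b'\le(2-\beta)(4\beta-1)$, we get
$$c_2\ge a^2-\tfrac K2-\tfrac13\ge\tfrac{15}2\beta^2-\tfrac{11}2\beta+\tfrac83>0.$$

The same bound on $b'$ gives $b'-b\le\frac65$ and $\xi\le\frac32$. Moreover $K\ge b+b'\ge3\beta>1$, so $K'>0$. Since $\frac43\sqrt{2/3}>1.088$, the inequality $c_3>0$ follows once we show
$$bW<\tfrac23,\qquad W:=(\xi-1)\big((n-1)\xi-1\big)-0.088\,n\xi.$$
There are three cases.

- Let $1\le\xi\le\frac32$. The function $W-\frac59(\xi^2-1)$ is convex in $\xi$, affine in $n$, and negative at the four corners of $[1,\frac32]\times[2,3]$. Hence $bW<\frac59(b'-b)\le\frac23$.
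- If $\frac1{n-1}\le\xi\le1$, then $W<0$.
- Let $\xi<\frac1{n-1}$. At $\beta=\frac1n$ we have $\xi^2\ge1$. At $\beta=\frac4n$ we have $\xi^2=\frac{(n-2)(3n+4)}{2(n+4)}\ge0.215$. Since $b'-0.215\,b$ is concave in $\beta$, it follows that $\xi>0.463$ throughout. In the present region $W$ decreases in both $\xi$ and $n$. Evaluating at $(0.463,\frac94)$ gives $W<0.135$. Finally $b\le\frac{400}{81}$, so $bW<\frac23$. $\square$

**Remark 4.3.** For $d=n=2$, $\gamma=-2$ and $v=1+\cos\omega$, formula (4.5) gives $\int_{S^1}\mathcal I\,d\omega=-3\pi$. By continuity, Lemma 4.2 fails in the plane for $n$ close to $2$. We do not know whether Theorem 2.2 holds there.

## 5. Proof of the Harnack inequality

*Proof of Theorem 2.2.* We take $x_0=0$ and $C_0=\Lambda^{1/n}$, where $\Lambda\ge2$ will be fixed in Step 2.

*Step 1. Selection of a time and a scale.* Put $t_1=t_0+T$ and
$$N(t)=\sup_{R\ge r}R^{-4/n}(u(t))_{B_R}.$$
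The function $N$ is continuous, and the supremum is attained. By (2.1), $N(t_0)^nT\ge\Lambda$. Hence there is a last time $t_*\in[t_0,t_1)$ at which $N(t_*)^n(t_1-t_*)=\Lambda$.

Let $\rho_*\ge r$ attain the supremum at time $t_*$. Then
$$h:=(u(t_*))_{B_{\rho_*}}=\Big(\frac{\Lambda\rho_*^4}{t_1-t_*}\Big)^{1/n}\ge(r^4/T)^{1/n}.\tag{5.1}$$
Shift $t_*$ to $0$ and apply (2.4) with $\rho_*$ and $h$, keeping the name $u$. The final time becomes $\Lambda$, and the radius $r$ becomes $\varepsilon=r/\rho_*\le1$. We have
$$(u(0))_{B_1}=1,\qquad(u(t))_{B_R}\le\Big(\frac\Lambda{\Lambda-t}\Big)^{1/n}R^{4/n}\quad(R\ge\varepsilon,\ 0\le t<\Lambda).\tag{5.2}$$
For $t\le\Lambda/2$, the last bound is at most $2R^{4/n}$.

*Step 2. A lower bound at each point.* For $x\in B_1$, put $A_x(t)=\int u^q(y,t)\phi(y-x)\,dy$. Jensen's inequality on dyadic balls, together with $4q/n<\delta$, gives $A_x\le C_1$ on $[0,\Lambda/2]$. By Lemma A.3, $A_x(t')\ge a_0>0$ at some time $t'\le1$. Neither $C_1$ nor $a_0$ depends on $\Lambda$.

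Since $\phi(y)(1+|y|)^{4q/n}$ is integrable, Hölder's inequality and (4.1) imply
$$A_x'\ge cA_x^{m/q}-C_2u^m(x,t).$$
Suppose that $C_2\int_0^{\Lambda/2}u^m(x,t)\,dt<a_0/2$. Then $A_x\ge a_0/2$ on $[t',\Lambda/2]$, and therefore
$$C_1\ge c\,(a_0/2)^{m/q}(\Lambda/2-1).$$
Fix $\Lambda=\Lambda(d,n)$ so large that this is false. We conclude that
$$\int_0^{\Lambda/2}u^m(x,t)\,dt\ge c\qquad\text{for every }x\in B_1.\tag{5.3}$$

*Step 3. Space-time bounds.* For $0<\eta\le1$, Morrey's inequality gives
$$u^m(x,t)\le8\inf_{B_\eta(x)}u^m(t)+C\eta^{4-d}\int_{B_\eta(x)}|\nabla u^{m/4}|^4dy.\tag{5.4}$$
Suppose that a solution satisfies $(u(t))_{B_R}\le2R^{4/n}$ for all $R\ge1$ on a time interval $I$ of length at most $\Lambda$. Then $A\le C$ on $I$, and $\inf_{B_\eta}u\le C\eta^{-d}$. Insert (5.4) with $x=0$ and small $\eta$ into (4.1), absorb the gradient term, and integrate in time. This gives
$$\int_I\int_{B_2}\big(u^m+|\nabla u^{m/4}|^4\big)\,dy\,dt\le C.\tag{5.5}$$
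In particular, (5.5) holds for our solution with $I=[0,\Lambda/2]$.

Next let $I_j=[(1-2^{-j})\Lambda,(1-2^{-j-1})\Lambda]$ and $h_j=2^{(j+1)/n}$ for $j\ge0$. After the scaling (2.4) with $\rho=1$ and $h=h_j$, the interval $I_j$ has length $\Lambda$, and (5.2) allows us to apply (5.5). Since $z^{n-p}\le1+z^m$, we get $\int_{I_j}\int_{B_2}u^{n-p}\le Ch_j^{-p}$. Summing over $j$,
$$\int_0^\Lambda\int_{B_2}u^{n-p}\,dy\,dt\le C.\tag{5.6}$$

*Step 4. Positivity on small balls.* By (5.3)–(5.5), there is a fixed $\eta=\eta(d,n)>0$ such that
$$\int_0^{\Lambda/2}\inf_{B_\eta(x)}u^m(t)\,dt\ge c\qquad\text{for all }x\in B_1.$$
The integrand is bounded above by (5.2). Hence there is $c_*>0$ such that
$$\Big|\Big\{t\le\Lambda/2:\ \inf_{B_\eta(x)}u(t)\ge c_*\Big\}\Big|\ge c_*\qquad\text{for all }x\in B_1.\tag{5.7}$$
Thus $\int_0^\Lambda u^n(x,t)\,dt\ge c_*^{n+1}$. In the original variables, the integral in (2.3) is at least $c_*^{n+1}\rho_*^4\ge c_*^{n+1}r^4$. This proves (2.3).

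We also obtain a lower bound on $\varepsilon$. If $\varepsilon\le\eta$, then (5.7) at $x=0$ and (5.2) at $R=\varepsilon$ give $c_*\le2\varepsilon^{4/n}$. So $\varepsilon\ge c$ in all cases.

*Step 5. The final time.* Cover $B_1$ by boundedly many balls $B_{\eta/2}(x_i)$ with $x_i\in B_1$. By (5.7), for each $i$ there is a time at which $u\ge c_*$ on $B_\eta(x_i)$. Apply Lemma A.2 from that time up to $\Lambda$, with a cutoff supported in $B_\eta(x_i)$. Using (5.6) and summing over $i$, we find
$$\int_{B_1}u^{-p}(\Lambda)\,dy\le C.$$
Since $c\le\varepsilon\le1$, this gives $(u^{-p}(\Lambda))_{B_\varepsilon}\le C$. Undoing the scaling and using (5.1) proves (2.2). $\square$

*Proof of Corollary 2.3.* We may assume $H<\infty$. Put $R=\max\{r,(2TH^n/c_0)^{1/4}\}$. Then (2.3) fails at $x_0$ for the radius $R$, so (2.1) fails for $\rho=R$. Hence
$$\int_{B_R(x_0)}u(t_0)\,dx\le CT^{-1/n}R^{d+4/n},$$
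which implies the claim. $\square$

## 6. Proof of the regularity of the free boundary

*Proof of Theorem 2.4. Step 1. The remaining waiting time.* We first check that the support is nondecreasing in time. If a ball meets $\operatorname{supp}u(t)$, it carries positive mass at slightly later times. At almost all of these times $u$ is continuous, hence bounded below on a smaller ball. By Lemma A.2, $u$ remains positive almost everywhere on that ball at all later times. This proves monotonicity. In particular, Definition 2.1 agrees with the definition in [9].

For $x\notin\operatorname{supp}u(t)$, put
$$\kappa(x,t)=\max_{\rho>0}\rho^{-4/n}(u(t))_{B_\rho(x)}\in(0,\infty).$$
By [9, Theorem 2.2], the waiting time at a point $x$ outside the initial support is at least $c(d,n)\kappa(x,0)^{-n}$. Apply this result and Theorem 2.2 to the solution restarted at time $t$. We obtain
$$c\,\kappa(x,t)^{-n}\le T^*(x)-t\le C_0^n\,\kappa(x,t)^{-n}\qquad\text{for }x\notin\operatorname{supp}u(t).\tag{6.1}$$
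Thus $0<T^*<\infty$ in $\Omega$, and $\Omega\cap\operatorname{supp}u(t)=\{T^*\le t\}$.

Now let $t'>T^*(x)$. By (6.1), $\kappa(x,t)\to\infty$ as $t\uparrow T^*(x)$. So (2.1) holds at some $t_0<T^*(x)$ with $T=t'-t_0$. By (2.2), $u^{-p}(t')$ is integrable near $x$. This proves b).

*Step 2. Hölder continuity.* Suppose that $B_R(x)$ is disjoint from $\operatorname{supp}u(t)$, and let $y\in B_{R/2}(x)$. Every ball $B_\rho(y)$ with positive mass has $\rho>R/2$, and so lies in $B_{2\rho}(x)$. Hence $\kappa(y,t)\le2^{d+4/n}\kappa(x,t)$. By (6.1), there is $\vartheta=\vartheta(d,n)\in(0,1)$ such that
$$T^*(y)-t>\vartheta\,(T^*(x)-t).\tag{6.2}$$
Thus $B_{R/2}(x)$ is still disjoint from the support at time $t+\vartheta(T^*(x)-t)$.

Start with $t=0$ and $R=D$, and iterate. The ball $B_{2^{-j}D}(x)$ is then disjoint from the support at time $(1-(1-\vartheta)^j)T^*(x)$. Defining $\alpha$ by $2^{-\alpha}=1-\vartheta$, we get
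$$T^*(x)-T^*(y)\le T^*(x)\big(2|x-y|/D\big)^\alpha\qquad\text{for }|x-y|<D.$$
If $|x-y|\le D/4$, we may exchange $x$ and $y$, both here and in (6.2) at $t=0$. This proves a).

*Step 3. The level sets.* Let $T^*(x)=t_1$ and $t<t_1$, and let $\rho(t)$ attain the maximum in $\kappa(x,t)$. Conservation of mass gives $\kappa(x,t)\le C\|u_0\|_{L^1}\rho(t)^{-d-4/n}$. Hence $\rho(t)\to0$ as $t\uparrow t_1$.

Rescale about $(x,t)$ so that $\rho(t)$ and the mean of $u(t)$ over $B_{\rho(t)}(x)$ become $1$. By (6.1), the remaining time lies between two positive constants. Again by (6.1), the mass in $B_4$ is bounded by a constant during the first half of this time.

Lemma A.3 shows that a fixed fraction of $B_{2\rho(t)}(x)$ belongs to the support strictly before $t_1$. That fraction is disjoint from $\{T^*=t_1\}$. So this closed subset of $\Omega$ has no point of density one, which proves c). $\square$

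## Appendix A. Auxiliary inequalities

### A.1. The entropy identity

Identities of this kind are used in [11, 12]. We include a proof for the class of functions needed here.

**Lemma A.1.** *Let $q\in(0,3-n)$. Let $G\in C[0,\infty)\cap C^\infty(0,\infty)$ satisfy $|G^{(j)}(z)|\le Cz^{q-j}$ for $j=1,2,3$. For every solution, every $\phi\in C^\infty(\mathbb R^d)$ and all $0\le t_1<t_2$,*
$$\int G(u)\phi\,dx\,\Big|_{t_1}^{t_2}=-\int_{t_1}^{t_2}\int_{\{u>0\}}\Delta u\;\nabla\cdot\big(u^n\nabla(G'(u)\phi)\big)\,dx\,dt.$$

*Proof.* Let $\zeta$ be smooth, with $\zeta=0$ on $[0,\frac12]$ and $\zeta=1$ on $[1,\infty)$. Define $G_\varepsilon$ by $G_\varepsilon'=G'\zeta(\cdot/\varepsilon)$ and $G_\varepsilon(0)=G(0)$.

Definition 2.5a and Hölder's inequality give $u,\nabla u\in L^{n+2}$ and $J\in L^{(n+2)/(n+1)}$. Mollifying the equation in space therefore justifies
$$\int G_\varepsilon(u)\phi\,dx\,\Big|_{t_1}^{t_2}=\int_{t_1}^{t_2}\int J\cdot\nabla(G_\varepsilon'(u)\phi)\,dx\,dt.$$
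For almost every $t$, the integrand has compact support in $\{u(t)>0\}$, so we can integrate by parts. With $m=n+q$, the resulting integrand is bounded, uniformly in $\varepsilon$, by
$$C\big(u^{m-2}|D^2u|^2+u^{m-4}|\nabla u|^4+u^m\big).$$
This is integrable by Definition 2.5b. Let $\varepsilon\to0$. $\square$

### A.2. Local entropies of negative order

The next estimate is the local entropy inequality of [4]. We verify it for every solution in our class.

**Lemma A.2.** *For $0<p<n-\frac32$, $0\le\varphi\in C_c^\infty(\mathbb R^d)$ and $0\le t_1<t_2$,*
$$\int\varphi^4u^{-p}(t_2)\,dx\le\int\varphi^4u^{-p}(t_1)\,dx+C\int_{t_1}^{t_2}\int u^{n-p}\big(|\nabla\varphi|^4+\varphi^2|D^2\varphi|^2\big)dx\,dt.$$

*Proof.* Fix $q\in(0,3-n)$. Define $G$ by
$$G''(z)=z^{q-2}(z+\varepsilon)^{-p-q},\qquad G(\infty)=G'(\infty)=0.$$
Lemma A.1 applies to $G$. Put $g=z^nG''$ and $k=zg'/g$. The function $k$ is decreasing, with values in $[n-2-p,\,n-2+q]\subset(-\frac12,1)$. Also $|z^nG'|\le Czg$ and $|(z^nG')'|\le Cg$, uniformly in $\varepsilon$.

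The time derivative of $\int G(u)\varphi^4dx$ equals
$$-\int\Delta u\,\nabla\cdot\big(\varphi^4g\nabla u+u^nG'\nabla\varphi^4\big)dx.$$
For its principal part we use the identity of [7] and then complete the square:
$$\begin{aligned}g(\Delta u)^2+g'|\nabla u|^2\Delta u&\equiv gQ(D^2u)-\tfrac13g''|\nabla u|^4\\&\equiv gQ\Big(D^2u-\frac{1-k}3\,\frac{\nabla u\otimes\nabla u}u\Big)+\frac{(1-k)(1+2k)-uk'}9\,g\,\frac{|\nabla u|^4}{u^2}.\end{aligned}$$
The last line is at least $cg(|D^2u|^2+|\nabla u|^4/u^2)$.

The hidden vector fields are bounded by $Cg(|\nabla u||D^2u|+|\nabla u|^3/u)$. The integrations by parts are justified by the cutoff used in Lemma A.1, since $g\le C_\varepsilon u^{n+q-2}$.

Young's inequality now bounds the time derivative by
$$C\int gu^2\big(|\nabla\varphi|^4+\varphi^2|D^2\varphi|^2\big)dx,$$
and $gu^2\le u^{n-p}$. As $\varepsilon\downarrow0$, $G$ increases to $z^{-p}/(p(p+1))$. Monotone convergence completes the proof. $\square$

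### A.3. Persistence of the local mass

The following argument adapts the coupled mass and energy estimates of [9, Section 5.1].

**Lemma A.3.** *For each $M\ge1$ there is $c=c(M,d,n)>0$ with the following property. If $(u_0)_{B_1}=1$ and $\int_{B_4}u(t)\,dx\le M$ for $0\le t\le1/M$, then*
$$|\{u(t)\ge c\}\cap B_2|\ge c\qquad\text{for some }t\le1/M.$$

*Proof.* Constants may depend on $M$. We use the time-weighted energy inequality of [9, Section 5.1, Step 2]. For $\nu\in(0,1)$, a smooth cutoff $\varphi$ and almost every $\tau$, it states
$$\begin{aligned}&\tau^\nu\int|\nabla u(\tau)|^2\varphi^6+c\int_0^\tau t^\nu\int\big(|\nabla u^{\frac{n+2}6}|^6+u^n|\nabla\Delta u|^2\big)\varphi^6\\&\quad\le C\int_0^\tau t^\nu\int u^{n+2}\big(|\nabla\varphi|^6+|D^2\varphi|^2|\nabla\varphi|^2\varphi^2+|D^2\varphi|^3\varphi^3\big)+\nu\int_0^\tau t^{\nu-1}\int|\nabla u|^2\varphi^6.\end{aligned}$$

For $2\le\rho\le4$, put $Z_\rho(t)=\int_{B_\rho}(|\nabla u^{(n+2)/6}|^6+u^n|\nabla\Delta u|^2)\,dx$. The mass bound, Hölder's inequality and the Gagliardo–Nirenberg inequality give
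$$\int_{B_\rho}|\nabla u|^2\le CZ_\rho^{1/3},\qquad\int_{B_\rho}u^j\le C(1+Z_\rho)^{\vartheta_j},\qquad\vartheta_j=\frac{d(j-1)}{dn+d+6},$$
for $j\in\{n,n+2\}$. Here $\vartheta_{n+2}<1$ and $\vartheta_n<\frac13$. We can therefore fix $\nu$ with $\frac12<\nu<\frac{1-\vartheta_n}{1+\vartheta_n}$. Set
$$E(\rho)=\operatorname*{ess\,sup}_{t<1/M}t^\nu\int_{B_\rho}|\nabla u|^2+\int_0^{1/M}t^\nu Z_\rho\,dt<\infty.$$
Since $t^{\nu-3/2}$ is integrable at $0$, the energy inequality yields, for $2\le\rho<\rho'\le4$,
$$E(\rho)\le C(\rho'-\rho)^{-6}(1+E(\rho'))^{\vartheta_{n+2}}+CE(\rho')^{1/3}.$$
Young's inequality and the standard iteration over radii give $E(2)\le C$.

Now test the equation with a cutoff between $B_1$ and $B_2$. We obtain
$$\begin{aligned}\int_{B_2}u(\tau)\,dx&\ge|B_1|-C\int_0^\tau(1+Z_2)^{\frac{1+\vartheta_n}2}dt\\&\ge|B_1|-C\Big(\int_0^\tau t^{-\nu\frac{1+\vartheta_n}{1-\vartheta_n}}dt\Big)^{\frac{1-\vartheta_n}2}.\end{aligned}$$
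By the choice of $\nu$, this is at least $|B_1|/2$ for all $\tau\le\tau_0$, where $\tau_0=\tau_0(M,d,n)\in(0,1/M]$.

At almost every $t\in(\tau_0/2,\tau_0)$, the bound on $E(2)$ and Poincaré's inequality also give $\|u(t)\|_{L^2(B_2)}\le C$. The lower bound in $L^1$ and the upper bound in $L^2$ imply the claim. $\square$
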